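\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=27mm]{geometry}
\usepackage{microtype,cite}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\T}{\mathbb T^3}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\budget}{\mathfrak E}
\newcommand{\en}{\mathfrak e}
\newcommand{\Mx}{\mathcal M}
\newcommand{\jv}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}
\title{Global smooth solutions of the three-dimensional hard-sphere Boltzmann
equation with spatial diffusion and large initial data}
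\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the three-dimensional hard-sphere Boltzmann equation with spatial
diffusion, $f_t+v\cdot\nabla_xf-\nu\Delta_xf=Q(f,f)$, has a unique global smooth
solution for every $\nu>0$ and every nonnegative, smooth, rapidly decreasing
datum, on the torus $\T$ and in $\R^3$. The collision operator is neither
truncated nor mollified. The data may be arbitrarily large and may contain
vacuum. The density is at most $C(1+t^{-3/2})$ on $\T$ and at most $Ct^{-3/2}$
on $\R^3$, where $C$ depends only on $\nu$, the mass and the energy. On $\T$ the
solution converges exponentially to the Maxwellian fixed by the conservation
laws. Hard spheres are the energy-critical case of the equation. We show that a
concentration of the density at length $r$ requires collisions at speeds of
order $1/r$, and we bound from below the energy of the collision products that
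escape without colliding again. Conservation of energy then limits both the
number of lengths at which concentration occurs and its duration.
\end{abstract}

\section{Introduction}\label{sec:intro}

A collision between two hard spheres can leave one of them faster than either
was before, and collisions become more frequent as the density and the relative
speed increase. This feedback could drive part of the energy of a gas into
smaller and smaller regions, at higher and higher speeds, within a finite time.
If the particles also diffuse in position, diffusion competes with such a
cascade, and in three dimensions the two effects have exactly the same scaling.
Theorems~\ref{thm:periodic} and~\ref{thm:cauchy} show that any positive amount
of diffusion prevents the cascade, however large the energy is. Smooth
solutions exist for all time, the density obeys a bound in which the datum
enters only through its mass and energy, and on the torus the gas relaxes
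exponentially to equilibrium.

The position $x$ ranges over $\Omega$, which is either $\T=\R^3/\mathbb Z^3$ or
$\R^3$. For a diffusion coefficient $\nu>0$, the distribution function
$f(t,x,v)\ge0$, $v\in\R^3$, solves
\begin{equation}\label{eq:boltzmann}
 f_t+v\cdot\nabla_xf-\nu\Delta_xf=Q(f,f),\qquad f(0)=f_0,
\end{equation}
with the hard-sphere collision operator
\begin{equation}\label{eq:Q}
 Q(g,f)(v)=\int_{\R^3}\int_{\Sph}|v-v_*|
 \bigl(g(v_*')f(v')-g(v_*)f(v)\bigr)\dd\sigma\dd v_* .
\end{equation}
Here $\mathrm d\sigma$ is the uniform probability measure on $\Sph$, and
\[
 a=|v-v_*|,\qquad \bar v=\frac{v+v_*}2,\qquad
 v'=\bar v+\frac a2\sigma,\qquad v_*'=\bar v-\frac a2\sigma .
\]
We write $f_*=f(v_*)$ and
\[
 \rho=\int f\dd v,\quad m=\int|v|f\dd v,\quad \en=\int|v|^2f\dd v,\qquad
 M=\int_\Omega\rho\dd x,\quad E=\int_\Omega\en\dd x .
\]
The mass $M$, the energy $E$ and the total momentum are conserved. Kinetic
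equations with a diffusion term in position were proposed by Klimontovich
\cite{Klim} as a common description of kinetic and hydrodynamic processes.
Abramov \cite{Abramov} studied a diffusive Boltzmann equation and its fluid
limits. The operator $Q$ remains local in $x$, and the diffusion has no
smoothing effect in $v$.

For $\nu=0$, DiPerna and Lions constructed global renormalized solutions for
large data \cite{DL89}. They had earlier treated the equation with an added
diffusion in velocity \cite{DL88}. Nonuniqueness of renormalized solutions for
hard spheres is the subject of the recent preprint \cite{OAI}. Unique global
solutions are known near a Maxwellian \cite{Ukai}, near vacuum \cite{IS}, for
weakly inhomogeneous data \cite{GMM}, and for data of large amplitude that are
close to a Maxwellian in an integral sense \cite{DHWY}. In one space dimension,
Biryuk, Craig and Panferov obtained large strong solutions under restrictions
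on the collision kernel \cite{BCP}.

For general large data in three dimensions, the regularity results are
conditional. Desvillettes and Villani proved convergence to equilibrium under
uniform a priori bounds \cite{DV}. Golding, Henderson and Silvestre propagated
velocity decay as long as a weighted supremum norm is integrable in time
\cite{GHS}, and He, Jiang, Kim, Lee and Park gave a criterion in terms of
kinetic concentration \cite{HJKLP}. Singularities do form when the kernel grows
sufficiently faster than the hard-sphere kernel. This was shown for the Landau
equation in \cite{BCGJVY} and for the cutoff Boltzmann equation in \cite{JSWZZ}.

Unconditional results for large data are available when the collision operator
itself is changed. Collisions may be spread out in space, as in the Povzner
equation \cite{Povzner} and the fuzzy Landau equation \cite{GGPTZ}.
Alternatively, the exclusion principle may supply a pointwise bound for $f$
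\cite{Dolbeault,GH}. On the fluid side, Huang and Zhou obtained global large
strong solutions of the three-dimensional quantum Navier--Stokes--Poisson
system for pressure exponents up to and including three \cite{HZ}. Its density
and effective momentum diffuse with a common Laplacian, as do the velocity
moments of \eqref{eq:boltzmann}. That system is closed by a barotropic pressure
law and has a second energy which controls $\nabla\sqrt\rho$. Neither property
is available for \eqref{eq:boltzmann}.

To our knowledge, global regularity of \eqref{eq:boltzmann} for large data has
been open for each $\nu>0$. We prove it with the operator \eqref{eq:Q}
unchanged and with no smallness, symmetry or positivity assumption on the
nonnegative datum. Our constants are not uniform as $\nu\downarrow0$, and we
make no claim about the case $\nu=0$.

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$ and
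$\jv v=(1+|v|^2)^{1/2}$. On the torus, $|x|$ is the distance from $x$ to the
origin. For $k\ge0$ and $1\le p\le\infty$, let $Y_{k,p}$ be the space with norm
\[
 \|f\|_{k,p}=\int_{\R^3}\jv v^k\|f(\cdot,v)\|_p\dd v .
\]
Let $\mathcal S$ be the Fr\'echet space of smooth functions on
$\Omega\times\R^3$ whose derivatives of all orders belong to every $Y_{k,1}$.
By Sobolev embedding, these derivatives are bounded, decrease rapidly in $v$
and belong to every $Y_{k,p}$.

\begin{definition}[Strong solution]\label{def:strong}
A strong solution on $[0,T]$ is a nonnegative mild solution of
\eqref{eq:boltzmann} such that, for every $k\ge0$,
\[
 f\in C([0,T];Y_{k,1}),\qquad \sup_{0\le t\le T}\|f(t)\|_{k,\infty}<\infty .
\]
Here a mild solution is one that satisfies Duhamel's formula for the operator
on the left of \eqref{eq:boltzmann}. The solution is global if these properties
hold for every $T>0$.
\end{definition}

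On the torus, a datum with $M>0$ determines a unique Maxwellian
\[
 \Mx(v)=M(2\pi\theta)^{-3/2}e^{-|v-u|^2/(2\theta)}
\]
with the same mass, momentum and energy.

\begin{theorem}\label{thm:periodic}
Let $\Omega=\T$, $\nu>0$ and $0\le f_0\in\mathcal S$ with $M>0$. Then
\eqref{eq:boltzmann} has a unique global strong solution, and
$f\in C^\infty([0,\infty);\mathcal S)$. There is a constant $C_{\rm den}\ge1$,
depending only on $\nu$, $M$ and $E$, such that for all $x\in\T$
\begin{equation}\label{eq:main-density}
 \rho(t,x)\le C_{\rm den}(1+t^{-3/2})\quad(t>0),\qquad
 \rho(t,x)\ge C_{\rm den}^{-1}\quad(t\ge2/\nu).
\end{equation}
There is a rate $\mu>0$, depending only on $\nu$ and $\Mx$, such that for every
$k\ge0$
\begin{equation}\label{eq:main-decay}
 \|f(t)-\Mx\|_{k,\infty}\le C_ke^{-\mu t},\qquad t\ge0,
\end{equation}
where $C_k$ depends on $k$, $\nu$ and $f_0$.
\end{theorem}

In the whole space the gas has finite mass and spreads out. Its density
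satisfies the same decay estimate as a solution of the heat equation.

\begin{theorem}\label{thm:cauchy}
Let $\Omega=\R^3$, $\nu>0$ and $0\le f_0\in\mathcal S$. Then
\eqref{eq:boltzmann} has a unique global strong solution, and
$f\in C^\infty([0,\infty);\mathcal S)$. There are a constant $C_{\rm den}$,
depending only on $\nu$, $M$ and $E$, and a function $F_\infty\in L^1(\R^3)$
such that, for all $t>0$,
\begin{equation}\label{eq:main-cauchy}
 \|\rho(t)\|_\infty\le C_{\rm den}t^{-3/2},\qquad
 \Bigl\|\int_{\R^3}f(t,x,\cdot)\dd x-F_\infty\Bigr\|_{L^1(\R^3)}
 \le C_{\rm den}t^{-1/2}.
\end{equation}
\end{theorem}

The difficulty is visible from scaling. With the kernel $|v-v_*|^\gamma$ in
\eqref{eq:Q}, the equation on $\R^3$ is invariant under
\begin{equation}\label{eq:scaling}
 f\mapsto f_\lambda(t,x,v)=\lambda^{-1-\gamma}f(\lambda^2t,\lambda x,v/\lambda),
\end{equation}
which multiplies the energy by $\lambda^{1-\gamma}$. Hard spheres, $\gamma=1$,
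are therefore energy-critical. A cloud of diameter $r$, with density and speeds
of order $1/r$, carries energy of order one. Each of its particles collides
about once during the time $r^2$ that diffusion needs to disperse it. We detect
such clouds by the quantity
\[
 \omega(t,r)=r\|e^{r^2\Delta}\rho(t)\|_\infty ,
\]
which measures the optical thickness of the gas at length $r$. The balance laws
for mass and momentum bound $\omega$ at small lengths in terms of $M$ and $E$
(Lemma~\ref{lem:critical}), but they do not make it small.

Smallness comes from the energy carried away by particles that do not collide.
If $\omega(t,r)\ge\varepsilon$, a definite number of collisions at speeds of
order $1/r$ has taken place shortly before $t$ (Lemma~\ref{lem:activity}).
Their products are emitted in a spread of directions. After averaging over
these directions, the probability of flying freely for a time $Kr^2$ is bounded
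below in terms of the sum of $\omega$ over the dyadic lengths between $r$ and
$Kr$ (Lemma~\ref{lem:escape}).

We use this estimate three times. With $K$ fixed, it shows that at a given time
$\omega\ge\varepsilon$ at only a bounded number of dyadic lengths. This
improves the survival probability to $cK^{-1/2}$ for large $K$. A second
application then shows that concentration at length $r$ occupies at most a
fraction $CK^{-1/2}$ of an interval of length $Kr^2$. Consequently every window
$[T-2d^2,T-d^2]$ contains a time with no concentration at lengths much smaller
than $d$. If there is concentration at a length comparable to $d$ at that time,
a third application leaves a fixed amount of energy at speeds of order $1/d$ at
time $T$. This can happen for only a bounded number of dyadic $d$. For any other
$d$, a small-data argument bounds $\rho(T)$ (Section~\ref{sec:upper}).

The last step follows Kato's method for the Navier--Stokes equations
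\cite{Kato}. Counting disjoint scales against a critical norm is the strategy
of Tao's quantitative version \cite{Tao} of the theorem of Escauriaza, Seregin
and \v Sver\'ak \cite{ESS}. Here positivity and free flight take the place of
Carleman inequalities. As in \cite[Sections~3 and~7]{HZ}, we estimate the
density through the heat representation of the balance laws, and we restart the
estimates at a selected time in a window preceding the observation time.

A bounded density does not by itself close the Povzner inequalities, because
moment production is quadratic in the local density of fast particles.
Section~\ref{sec:continuation} controls that density in $L^2$ and proves
existence, uniqueness and smoothness. Sections~\ref{sec:relaxation}
and~\ref{sec:whole} treat large times on $\T$ and $\R^3$. Only the proof of
\eqref{eq:main-decay} uses the entropy, together with two published theorems
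stated in Section~\ref{sec:relaxation}. Appendix~\ref{app:truncated} constructs
the approximate solutions.

\section{Balance laws and critical estimates}\label{sec:structure}

The substitution $f(t,x,v)=\nu^{-3}\tilde f(\nu t,x,v/\nu)$ turns
\eqref{eq:boltzmann} into the same equation with $\nu=1$. It preserves the mass
and divides the energy by $\nu^2$. From now on $\nu=1$.

The a priori estimates must also cover approximate equations. We therefore
allow the factor $|v-v_*|$ in \eqref{eq:Q} to be replaced by a measurable
kernel
\begin{equation}\label{eq:B}
 B=B(t,x,a),\qquad 0\le B\le a,
\end{equation}
and write $Q_B$ for the resulting operator. A strong solution of the equation
with $Q_B$ is called \emph{admissible}. Admissible solutions conserve mass,
momentum and energy. Throughout Sections~\ref{sec:structure}--\ref{sec:upper},
$f$ is admissible, $\budget\ge1+M+E$ is fixed, and positive constants $c,C$
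depend only on $\budget$. Any further dependence is shown by a subscript. In
particular, no constant depends on $B$. We set $R(t)=\|\rho(t)\|_\infty$.

\subsection{Duhamel formulas and kernel bounds}
Write $Q_B(f,f)=Q^+-Lf$. The gain term and the collision frequency satisfy
\begin{equation}\label{eq:weak}
 \int Q^+\varphi\dd v=\iint Bff_*\int_{\Sph}\varphi(v')\dd\sigma\dd v\dd v_*,
 \qquad L=\int Bf_*\dd v_*\le|v|\rho+m .
\end{equation}
The inner integral over $\Sph$ is symmetric in $v$ and $v_*$. Thus the outer
integral equals twice its part over $\{|v_*|\le|v|\}$, where $a\le2|v|$ and
$|v'|\le2|v|$. Minkowski's and H\"older's inequalities give
\begin{equation}\label{eq:bilinear}
 \|Q_B(g,h)\|_{k,p}\le C_k\|g\|_{k+1,p_1}\|h\|_{k+1,p_2},\qquad
 \frac1p=\frac1{p_1}+\frac1{p_2}.
\end{equation}

Let $G_\tau$ be the heat kernel of $\Omega$, and let
$S(\tau)g(x,v)=(G_\tau*g(\cdot,v))(x-\tau v)$. For $t_0\le t$,
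\begin{equation}\label{eq:duhamel}
 f(t)=S(t-t_0)f(t_0)+\int_{t_0}^tS(t-s)(Q^+-Lf)(s)\dd s .
\end{equation}
Dropping $Lf$ gives an upper bound. For lower bounds, let $U(t,s)$ be the
evolution operator of $\partial_t+v\cdot\nabla_x-\Delta_x+L$. At fixed $v$ the
potential $L$ is bounded, so $U$ is well defined and preserves positivity, and
\begin{equation}\label{eq:damped}
 f(t)=U(t,t_0)f(t_0)+\int_{t_0}^tU(t,s)Q^+(s)\dd s .
\end{equation}
By the Feynman--Kac formula, a unit mass placed at $(y,v)$ at time $s$ has, at
time $t$, the mass
$\mathbb E\exp(-\int_0^{t-s}L(s+\tau,y+\tau v+W_\tau,v)\dd\tau)$. Here $W$ is
Brownian motion and $W_\tau$ has density $G_\tau$. Jensen's inequality
therefore gives, for $g\ge0$,
\begin{equation}\label{eq:survival}
\begin{gathered}
 \int_\Omega U(t,s)g(x,v)\dd x\ge\int_\Omega g(y,v)e^{-\mathcal O(s,y,v)}\dd y,\\
 \mathcal O(s,y,v)=\int_0^{t-s}\bigl(G_\tau*L(s+\tau,\cdot,v)\bigr)(y+\tau v)\dd\tau .
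\end{gathered}
\end{equation}

For $0<\tau\le1$, $1\le p\le\infty$ and $j=0,1,2$, we have on both domains
\begin{equation}\label{eq:heat}
 \|\nabla^jG_\tau\|_p\le C\tau^{-\frac j2-\frac32(1-\frac1p)},\qquad
 G_\tau(z)\le C\tau^{-3/2}e^{-|z|^2/(8\tau)} .
\end{equation}
Also $G_\tau(z)\ge(4\pi\tau)^{-3/2}e^{-|z|^2/(4\tau)}$ for all $\tau>0$, and
$\|G_\tau*g\|_\infty$ is nonincreasing in $\tau$. If $\Lambda\ge1$,
$h\le\tau\le\Lambda^2h$ and $b\in\R^3$ satisfies $|b|\le\Lambda\sqrt h$, then
\begin{equation}\label{eq:shift}
 G_\tau(z-b)\le C\Lambda^3G_{2\Lambda^2h}(z).
\end{equation}
On $\R^3$ this follows from $|z-b|^2\ge|z|^2/2-|b|^2$, and on $\T$ by
periodization.

The products of one collision spread over an expanding sphere. Their
contribution to the density after a time $\tau$ is described by
\[
 \mathcal K_\tau(z;v,v_*)=a\int_{\Sph}G_\tau(z-\tau v')\dd\sigma .
\]

\begin{lemma}\label{lem:sphere}
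For $0<\tau\le1$,
\begin{align}
 \|\mathcal K_\tau\|_\infty&\le C\bigl(\tau^{-2}+a\tau^{-1/2}\bigr),\label{eq:K-sup}\\
 \|\mathcal K_\tau\|_2&\le C\kappa(\tau,a),\qquad
 \kappa(\tau,a):=\tau^{-3/4}\min\{a,\tau^{-1/2}\}+a\tau^{-1/4}.\label{eq:K-two}
\end{align}
\end{lemma}
\begin{proof}
The point $\tau v'$ is uniformly distributed on a sphere of radius
$b=a\tau/2$. It lies in a given Euclidean ball of radius $d$ with probability
at most $Cd^2/b^2$. If $d\le1$, at most $C(1+b^2)$ lattice translates of that
ball meet the sphere. Hence on either domain, and for every $d>0$, a ball of
radius $d$ has probability at most $Cd^2(b^{-2}+1)$. Integrating the Gaussian
bound in \eqref{eq:heat} over its level sets gives
\[
 \|\mathcal K_\tau\|_\infty\le Ca\tau^{-3/2}\bigl(\min\{1,(a^2\tau)^{-1}\}+\tau\bigr).
\]
This implies \eqref{eq:K-sup}, since $\min\{a,(a\tau)^{-1}\}\le\tau^{-1/2}$.
Interpolation with $\|\mathcal K_\tau\|_1=a$ gives \eqref{eq:K-two}.
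\end{proof}

Recall that $\omega(t,r)=r\|G_{r^2}*\rho(t)\|_\infty$. This quantity controls
the first term in \eqref{eq:duhamel}.

\begin{lemma}\label{lem:free}
For $0<\tau\le1$ and $\Lambda\ge1$,
\begin{equation}\label{eq:free}
 \sqrt\tau\,\Bigl\|\int S(\tau)f(t_0)\dd v\Bigr\|_\infty
 \le C\Lambda^3\omega(t_0,\sqrt\tau)+C\Lambda^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
For $|v|\le\Lambda/\sqrt\tau$, apply \eqref{eq:shift} with $h=\tau$. The
remaining particles have total mass at most $E\tau/\Lambda^2$, and
$\|G_\tau\|_\infty\le C\tau^{-3/2}$.
\end{proof}

\subsection{Bounds at the critical scaling}
From here through Section~\ref{sec:restart}, the solution is considered on
$[0,T]$, where $0<T\le1$. Set
\begin{equation}\label{eq:ell}
 \ell=(T/2)^{3/2},\qquad\text{so that}\qquad \ell\le1,\quad \ell^2\le T/8 .
\end{equation}
A length is called \emph{dyadic} if it equals $2^{-i}\ell$ for an integer
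$i\ge0$.

\begin{lemma}\label{lem:critical}
There is $C_0=C_0(\budget)\ge1$ such that, for $t\in[T/2,T]$, $0<r\le\ell$ and
$z\ge C_0/\ell$,
\begin{gather}
 \omega(t,r)\le C,\qquad \|G_{r^2}*m(t)\|_\infty\le Cr^{-2},\label{eq:morrey}\\
 \int_{\{\rho(t)>z\}}\rho(t)^2\dd x\le C/z .\label{eq:weak-three}
\end{gather}
\end{lemma}
\begin{proof}
Let $j=\int vf\dd v$ and $\Pi=\int v\otimes v\,f\dd v$. The collision
invariants give
\begin{equation}\label{eq:balance}
 \rho_t-\Delta\rho=-\Div j,\qquad j_t-\Delta j=-\Div\Pi,
\end{equation}
with $|j|\le m$, $\|m\|_1\le\budget$ and $\|\Pi\|_1\le\budget$. For
$0<h\le T/2$ put
\[
 p_h=G_h*\rho(t-h)-h\Div G_h*j(t-h).
\]
By \eqref{eq:balance}, $\partial_hp_h=-h\Div\Div G_h*\Pi(t-h)$, and
$p_h\to\rho(t)$ in $L^1$ as $h\downarrow0$. From \eqref{eq:heat},
\[
 \|\partial_hp_h\|_1\le C,\qquad \|\partial_hp_h\|_\infty\le Ch^{-3/2},\qquad
 \|p_{T/2}\|_\infty\le C/\ell .
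\]
Integrate the first bound over $(0,r^2)$ and the second over $(r^2,T/2)$. For
$r\le\ell$ this gives, with a constant $C_1\ge1$,
\[
 \|\rho(t)-p_{r^2}\|_1\le Cr^2,\qquad \|p_{r^2}\|_\infty\le C_1/r .
\]
Convolution with $G_{r^2}$ proves $\omega(t,r)\le C$. The bound for $m$ follows
from $(G_{r^2}*m)^2\le(G_{r^2}*\rho)(G_{r^2}*\en)\le Cr^{-1}r^{-3}$.

Take $C_0=2C_1$ and $r=C_0/z$. On $\{\rho>z\}$ we have
$\rho\le2|\rho-p_{r^2}|$, so $\int_{\{\rho>z\}}\rho\dd x\le Cz^{-2}$. Therefore
\[
 \int_{\{\rho>z\}}\rho^2\dd x
 =z\int_{\{\rho>z\}}\rho\dd x+\int_z^\infty\!\int_{\{\rho>z'\}}\rho\dd x\dd z'
 \le C/z . \qedhere
\]
\end{proof}

\section{Collisions and the escape of energy}\label{sec:escape}

For $r>0$ and $N\ge2$, let $\mathcal C(r,N)$ be the set of $(s,y,v,v_*)$ such
that
\begin{equation}\label{eq:collision-set}
 |v|\le N/r,\qquad |v_*|\le N/r,\qquad a\ge1/(Nr),\qquad \rho(s,y)\le N/r .
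\end{equation}
For a time interval $I$, the normalized number of such collisions is
\[
 \mathcal A(I;r,N)=r^{-2}\int_I\int_\Omega\iint
 \mathbf 1_{\mathcal C(r,N)}Bff_*\dd v\dd v_*\dd y\dd s .
\]
We first show that concentration forces $\mathcal A$ to be bounded below, and
then follow the particles that these collisions produce.

\subsection{Collisions preceding a concentration}

\begin{lemma}\label{lem:activity}
For every $\varepsilon>0$ there is $N=N(\varepsilon)\ge2$, depending also on
$\budget$, with the following property. Suppose that $Nr\le\ell$,
$[t-N^2r^2,t]\subset[T/2,T]$ and $\omega(t,r)\ge\varepsilon$. Then
\begin{equation}\label{eq:activity}
 \mathcal A([t-N^2r^2,t];r,N)\ge1/N .
\end{equation}
\end{lemma}
\begin{proof}
We choose first $K\ge2$ and then $N\ge\max\{2K,C_0\}$. Particles with
$|v|>K/r$ have mass at most $Er^2/K^2$, so they contribute at most $CK^{-2}$ to
$\omega(t,r)$. For the other particles apply \eqref{eq:duhamel} on
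$I=[t-K^2r^2,t]$. By \eqref{eq:free} with $\Lambda=1$ and \eqref{eq:morrey},
the first term contributes at most $C/K$. Fix $K=K(\varepsilon)$ so that these
two contributions add up to at most $\varepsilon/2$. Then, for some
$x\in\Omega$,
\[
 \frac\varepsilon4\le r\int_I\int_\Omega\iint Bff_*\int_{\Sph}
 \mathbf 1_{\{|v'|\le K/r\}}G_{r^2+t-s}\bigl(x-y-(t-s)v'\bigr)
 \dd\sigma\dd v\dd v_*\dd y\dd s .
\]
Apply \eqref{eq:shift} with $h=r^2$ and $\Lambda=K^3$. This gives
\begin{equation}\label{eq:localized}
 \frac\varepsilon4\le CK^9r^{-2}\int_I\int_\Omega g(y)\iint
 B\chi ff_*\dd v\dd v_*\dd y\dd s,
\end{equation}
where
\[
 g(y)=r^3G_{2K^6r^2}(x-y),\qquad
 \chi(v,v_*)=\int_{\Sph}\mathbf 1_{\{|v'|\le K/r\}}\dd\sigma .
\]
We have $\|g\|_\infty\le C$ and $\|g\|_1=r^3$. Splitting at $\rho=C_0/r$ and
using \eqref{eq:weak-three}, we obtain $\int g\rho^2\dd y\le Cr$. Since $v'$ is
uniform on a sphere of diameter $a$,
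\[
 B\chi\le\min\{a,CK^2r^{-2}a^{-1}\}\le CK/r .
\]

We now remove the complement of $\mathcal C(r,N)$ from \eqref{eq:localized}.
Suppose that $\max\{|v|,|v_*|\}>N/r$ and $\chi\ne0$. The sphere contains $v$,
$v_*$ and a point of modulus at most $K/r$. Hence $a\ge N/(2r)$ and
$B\chi\le CK^2/(Nr)$. The same bound for $B\chi$ holds if $a<1/(Nr)$. At each
time, these two cases contribute at most $CK^2/N$ to the integral in
$(y,v,v_*)$. By \eqref{eq:weak-three}, the set $\{\rho>N/r\}$ contributes at
most $CK/N$. As $|I|=K^2r^2$,
\[
 \frac\varepsilon4\le CK^9\bigl(\mathcal A(I;r,N)+K^4/N\bigr).
\]
This gives \eqref{eq:activity} when $N$ is large in terms of $\varepsilon$ and
$\budget$.
\end{proof}

\subsection{Survival of the collision products}
For an interval $I\subset[0,t]$, set
\[
 f_I(t)=\int_IU(t,s)Q^+(s)\dd s .
\]
This is the distribution of the particles whose last collision before $t$ took
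place in $I$. By \eqref{eq:damped}, intervals $I_1,\dots,I_n\subset[0,t]$ with
disjoint interiors satisfy
\begin{equation}\label{eq:disjoint}
 f_{I_1}(t)+\dots+f_{I_n}(t)\le f(t).
\end{equation}
Let $\Sigma(r,N)=\{v:1/(2Nr)\le|v|\le2N/r\}$. It is essential in the next
lemma that the constants do not depend on $K$.

\begin{lemma}\label{lem:escape}
Let $N\ge2$, $K\ge N^2$, $Kr\le\ell$ and $[t-Kr^2,t]\subset[T/2,T]$. Let
$I\subset[t-Kr^2,t]$ be an interval of length $N^2r^2$ with
$\mathcal A(I;r,N)\ge1/N$. Then
\begin{equation}\label{eq:escape}
 \int_\Omega\int_{\Sigma(r,N)}|v|^2f_I(t)\dd v\dd x\ge c_Ne^{-C_N\Theta},\qquad
 \Theta=\sup_{s\in I}\sum_{i\ge0,\ 2^i\le K}\omega(s,2^ir).
\end{equation}
\end{lemma}
\begin{proof}
We keep only the collisions in $\mathcal C(r,N)$ and the directions in the
hemisphere $H=\{\sigma\in\Sph:\sigma\cdot\bar v\ge0\}$. For $s\in I$, define
$q(s,y,w)$ by
\[
 \int q(s,y,w)\varphi(w)\dd w
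 =\iint\mathbf 1_{\mathcal C(r,N)}Bff_*\int_H\varphi(v')\dd\sigma\dd v\dd v_* .
\]
Then $0\le q\le Q^+$ by \eqref{eq:weak}. On $H$ we have
$|v'|\ge\sigma\cdot v'\ge a/2$, so $q$ vanishes unless $w\in\Sigma(r,N)$.
Writing $|q|$ for the integral of $q$ over $I\times\Omega\times\R^3$, we have
\begin{equation}\label{eq:q-bounds}
 |q|\ge\frac{r^2}{2N},\qquad \int q(s,y,w)\dd w\le2N^3r^{-3}.
\end{equation}
By \eqref{eq:survival} and Jensen's inequality for the probability density
$q/|q|$, the left side of \eqref{eq:escape} is at least
\[
 (2Nr)^{-2}|q|\exp\Bigl(-|q|^{-1}\int q\,\mathcal O\dd w\dd y\dd s\Bigr).
\]
It remains to show that the $q$-average of $\mathcal O$ is at most
$C_N(1+\Theta)$.

Since $m\le\rho/r+r\en$, we have $L\le(2N+1)\rho/r+r\en$ at velocities in
$\Sigma(r,N)$. Thus $\mathcal O\le\mathcal O_1+(2N+1)\mathcal O_2$, where
\begin{align*}
 \mathcal O_1&=r\int_0^{t-s}(G_\tau*\en(s+\tau))(y+\tau w)\dd\tau,\\
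 \mathcal O_2&=r^{-1}\int_0^{t-s}(G_\tau*\rho(s+\tau))(y+\tau w)\dd\tau .
\end{align*}

\emph{The energy term.}
The times $\tau\ge r^2$ contribute at most
$Cr\int_{r^2}^\infty\tau^{-3/2}\dd\tau\le C$ to $\mathcal O_1$. For
$\tau\le r^2$ we have $|\tau w|\le2N\sqrt\tau$. By \eqref{eq:shift} and
\eqref{eq:q-bounds},
\[
 \iint q(s,y,w)(G_\tau*\en(s+\tau))(y+\tau w)\dd w\dd y
 \le C_Nr^{-3}\|G_{8N^2\tau}*\en(s+\tau)\|_1\le C_Nr^{-3}.
\]
Multiply by $r$ and integrate over these $\tau$ and over $s\in I$. The result
is at most $C_N|I|\le C_N|q|$. Hence the $q$-average of $\mathcal O_1$ is at
most $C_N$.

\emph{The density term.}
By \eqref{eq:morrey}, the times $\tau\le r^2$ contribute at most
$Cr^{-1}\int_0^{r^2}\tau^{-1/2}\dd\tau\le C$ to $\mathcal O_2$. Divide the
remaining times into the blocks
\[
 h\le\tau\le h',\qquad h=2^ir^2<t-s,\quad h'=\min\{2h,t-s\},\quad i\ge0 .
\]
Each block has $2^i\le K$. The first equation in \eqref{eq:balance} gives
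\[
 G_\tau*\rho(s+\tau)=G_{2\tau}*\rho(s)-\int_0^\tau\Div G_{2\tau-\tau'}*j(s+\tau')\dd\tau'.
\]
For $h\le\vartheta\le4h$ we have $G_\vartheta\le CG_{8h}$ and
$|\nabla G_\vartheta|\le Ch^{-1/2}G_{8h}$. Throughout the block, therefore,
\begin{equation}\label{eq:frozen}
 G_\tau*\rho(s+\tau)\le C\phi,\qquad
 \phi=G_{8h}*\Bigl(\rho(s)+h^{-1/2}\int_0^{h'}m(s+\tau')\dd\tau'\Bigr).
\end{equation}
The function $\phi$ does not depend on $\tau$. On the torus we regard it as a
periodic function on $\R^3$.

Fix $(s,y,v,v_*)\in\mathcal C(r,N)$, and put $d=h/r=2^ir\le\ell$. The map
\[
 [h,h']\times H\to\R^3,\qquad(\tau,\sigma)\mapsto\tau v'=\tau\Bigl(\bar v+\frac a2\sigma\Bigr),
\]
is at most two-to-one, because a ray meets a sphere at most twice. Its image
lies in the ball $\{|z|\le4Nd\}$. Its Jacobian is
\[
 \Bigl(\frac{\tau a}2\Bigr)^2\Bigl(\sigma\cdot\bar v+\frac a2\Bigr)
 \ge\frac{h^2}{8N^3r^3}.
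\]
The area formula and the Gaussian lower bound for $G_{d^2}$ on that ball give
\begin{align*}
 r^{-1}\int_h^{h'}\!\int_H\phi(y+\tau v')\dd\sigma\dd\tau
 &\le C_Nd^{-2}\int_{\{z\in\R^3:|z|\le4Nd\}}\phi(y+z)\dd z\\
 &\le C_Nd\,\|G_{d^2}*\phi\|_\infty\\
 &\le C_N\bigl(\omega(s,d)+h^{1/2}d^{-1}\bigr).
\end{align*}
On the torus, the second line uses the Euclidean Gaussian before
periodization. The third line follows from \eqref{eq:frozen} and the bound for
$m$ in \eqref{eq:morrey}. Since $h^{1/2}d^{-1}=2^{-i/2}$, summing over the
blocks yields
\[
 \int_H\mathcal O_2(s,y,v')\dd\sigma\le C_N(1+\Theta).
\]
By the definition of $q$, the $q$-average of $\mathcal O_2$ satisfies the same
bound.
\end{proof}

\subsection{The number of lengths and the duration of concentration}
By \eqref{eq:morrey}, the quantity in \eqref{eq:escape} always satisfies
\begin{equation}\label{eq:theta-crude}
 \Theta\le C(1+\log K).
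\end{equation}
This is sufficient when $K$ is fixed. It leads to the following count, which in
turn makes the coefficient of $\log K$ as small as we wish.

\begin{lemma}\label{lem:few-lengths}
For every $\varepsilon>0$ there is $J(\varepsilon)$, depending also on
$\budget$, such that for each $t\in[3T/4,T]$ at most $J(\varepsilon)$ dyadic
lengths $r$ satisfy $\omega(t,r)\ge\varepsilon$.
\end{lemma}
\begin{proof}
Let $N=N(\varepsilon)$. At most $1+2\log_2N$ dyadic lengths have $N^2r>\ell$.
Consider any other dyadic $r$ with $\omega(t,r)\ge\varepsilon$. By
\eqref{eq:ell}, the interval $I=[t-N^2r^2,t]$ lies in $[T/2,T]$.
Lemma~\ref{lem:activity}, Lemma~\ref{lem:escape} with $K=N^2$, and
\eqref{eq:theta-crude} show that $f(t)$ has energy at least $c_N$ in
$\Sigma(r,N)$. A velocity belongs to at most $1+\log_2(4N^2)$ of these shells,
and the total energy is $E$.
\end{proof}

\begin{lemma}\label{lem:few-times}
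Let $\varepsilon>0$ and $K\ge N(\varepsilon)^2$. Suppose that $r$ is dyadic,
$2Kr\le\ell$ and $t\in[7T/8,T]$. Then
\begin{equation}\label{eq:few-times}
 \bigl|\{s\in[t-Kr^2,t]:\omega(s,r)\ge\varepsilon\}\bigr|
 \le C_\varepsilon K^{1/2}r^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $N=N(\varepsilon)$. In the set under consideration, choose a maximal family
$s_1,\dots,s_n$ with mutual distances at least $N^2r^2$. The set has measure at
most $2nN^2r^2$. The intervals $I_j=[s_j-N^2r^2,s_j]$ have disjoint interiors
and lie in $[t-2Kr^2,t]$. This interval is contained in $[3T/4,T]$, because
$2Kr^2\le\ell^2\le T/8$. By Lemma~\ref{lem:activity}, we may apply
Lemma~\ref{lem:escape} to each $I_j$, with $2K$ in place of $K$.

For every $\delta>0$, Lemma~\ref{lem:few-lengths} and \eqref{eq:morrey} give
\[
 \Theta\le CJ(\delta)+\delta(2+\log_2K).
\]
Choose $\delta=\log2/(2C_N)$, where $C_N$ is the constant in \eqref{eq:escape}.
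This choice depends only on $\varepsilon$ and $\budget$. Each $f_{I_j}(t)$ then
has energy at least $c_\varepsilon K^{-1/2}$. By \eqref{eq:disjoint},
$nc_\varepsilon K^{-1/2}\le E$, which proves \eqref{eq:few-times}.
\end{proof}

\section{A pointwise bound for the density}\label{sec:upper}

Since $\rho$ and $j$ are bounded for an admissible solution, the first equation
in \eqref{eq:balance} shows that $R(t)$ is continuous for $t>0$. We derive an
integral inequality for $R$ and start it at a time when $\omega$ is small.

\subsection{An integral inequality}

\begin{lemma}\label{lem:volterra}
For $0<t-t_0\le1$, with $\tau=t-s$ in the integral,
\begin{align}
 R(t)&\le\Bigl\|\int S(t-t_0)f(t_0)\dd v\Bigr\|_\infty\notag\\
 &\quad+C\int_{t_0}^t\Bigl[\tau^{-1/2}R(s)\bigl(1+\|G_\tau*\rho(s)\|_\infty\bigr)
 +\tau^{-4/5}R(s)^{7/5}\Bigr]\dd s .\label{eq:volterra}
\end{align}
\end{lemma}
\begin{proof}
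By \eqref{eq:weak},
\[
 \int S(\tau)Q^+(s)(x,v)\dd v
 \le2\int_\Omega\iint_{\{|v_*|\le|v|\}}ff_*\mathcal K_\tau(x-y;v,v_*)\dd v_*\dd v\dd y .
\]
First consider $D=\{(y,v):|x-y|<4\tau|v|\}$. For any $d>0$, a point of $D$ has
$|x-y|\le d$ or $|v|\ge d/(4\tau)$. Hence
\[
 \iint_Df(s)\dd v\dd y\le C\inf_{d>0}\bigl(R(s)d^3+\tau^2d^{-2}\bigr)
 \le CR(s)^{2/5}\tau^{6/5}.
\]
By \eqref{eq:K-sup} and $\|m\|_1\le\budget$, the contribution of $D$ is at most
$CR(s)(\tau^{-4/5}R(s)^{2/5}+\tau^{-1/2})$.

Outside $D$ we have $|x-y-\tau v'|\ge|x-y|/2$ and $a\le|x-y|/(2\tau)$. By
\eqref{eq:heat},
\[
 \mathcal K_\tau(x-y;v,v_*)\le C\tau^{-5/2}|x-y|e^{-|x-y|^2/(32\tau)}
 \le C\tau^{-1/2}G_{16\tau}(x-y).
\]
This part contributes at most $C\tau^{-1/2}R(s)\|G_\tau*\rho(s)\|_\infty$.
Insert both bounds in \eqref{eq:duhamel}.
\end{proof}

\subsection{Selection of a starting time}\label{sec:restart}

\begin{lemma}\label{lem:small}
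There are $\varepsilon_0,r_*\in(0,1]$, depending only on $\budget$, with the
following property. Let $t_0\in[T/2,T)$, and let $r_0\le r_*$ be dyadic. If
$\omega(t_0,r)\le\varepsilon_0$ for every dyadic $r\le r_0$, then
\begin{equation}\label{eq:small}
 R(t)\le(t-t_0)^{-1/2}\qquad\bigl(t_0<t\le\min\{T,t_0+r_0^2\}\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Since $\omega(t_0,r)/r$ is nonincreasing in $r$, we have
$\omega(t_0,r)\le2\varepsilon_0$ for all $r\le r_0$. Take
$\Lambda=\varepsilon_0^{-1/5}$ in \eqref{eq:free}. The first term in
\eqref{eq:volterra} is then at most $C\varepsilon_0^{2/5}(t-t_0)^{-1/2}$. In
the integral we have $\tau\le\ell^2$, so \eqref{eq:morrey} gives
\[
 \|G_\tau*\rho(s)\|_\infty\le\min\{R(s),C\tau^{-1/2}\}\le CR(s)^{2/5}\tau^{-3/10}.
\]
Set $Z(t)=\sup_{t_0<s\le t}(s-t_0)^{1/2}R(s)$. This function is continuous and
tends to zero as $t\downarrow t_0$. Using
\[
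 \int_{t_0}^t\frac{\mathrm ds}{(t-s)^{1/2}(s-t_0)^{1/2}}=\pi,\qquad
 \int_{t_0}^t\frac{\mathrm ds}{(t-s)^{4/5}(s-t_0)^{7/10}}=C(t-t_0)^{-1/2},
\]
we obtain $Z\le C_2(\varepsilon_0^{2/5}+r_*Z+Z^{7/5})$, with
$C_2=C_2(\budget)$. Choose $z_*\in(0,1]$ with $C_2z_*^{2/5}\le1/4$. Then choose
$r_*$ and $\varepsilon_0$ so that $C_2r_*\le1/4$ and
$C_2\varepsilon_0^{2/5}\le z_*/4$. The inequality excludes the value $Z=z_*$.
Hence $Z<z_*\le1$.
\end{proof}

\begin{proposition}\label{prop:upper}
Every admissible solution on $[0,T]$, $0<T\le1$, satisfies
\begin{equation}\label{eq:upper}
 R(T)\le CT^{-3/2},
\end{equation}
where $C$ depends only on $\budget$.
\end{proposition}
\begin{proof}
Let $N_0=N(\varepsilon_0)$. For a dyadic $d\le\ell/2$, the window
$I_d=[T-2d^2,T-d^2]$ lies in $[7T/8,T]$. Let $K\ge N_0^2$ be a power of two,
and put $r=d/K$. Divide $I_d$ into $K$ intervals of length $Kr^2$. Since
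$2Kr=2d\le\ell$, Lemma~\ref{lem:few-times} applies to each of them, and
\[
 \bigl|\{s\in I_d:\omega(s,d/K)\ge\varepsilon_0\}\bigr|\le CK^{-1/2}d^2 .
\]
Fix a power of two $K_0\ge N_0^2$, depending only on $\budget$, so that the sum
of the right sides over the powers of two $K\ge K_0$ is less than $d^2$. There
is then a time $t_d\in I_d$ with
\begin{equation}\label{eq:good-time}
 \omega(t_d,r)<\varepsilon_0\qquad\text{for all dyadic }r\le d/K_0 .
\end{equation}

Put $K_1=N_0^2+2K_0^2$, and consider only dyadic $d\le r_*\ell/(2K_1)$. Call
$d$ \emph{exceptional} if $\omega(t_d,r)\ge\varepsilon_0$ for some dyadic $r$
with $d/K_0<r\le2d$. For such $d$ and $r$ we have $K_1r\le\ell$ and
\[
 I:=[t_d-N_0^2r^2,t_d]\subset[T-K_1r^2,T]\subset[T/2,T].
\]
Apply Lemma~\ref{lem:activity} at time $t_d$, and then Lemma~\ref{lem:escape}
with $t=T$ and $K=K_1$. By \eqref{eq:theta-crude},
\[
 \int_\Omega\int_{\{1/(4N_0d)\le|v|\le2N_0K_0/d\}}|v|^2f(T)\dd v\dd x\ge c .
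\]
As $d$ runs through the dyadic lengths, these shells have bounded overlap. The
number of exceptional $d$ is therefore bounded in terms of $\budget$.

It follows that some $d$ with $c\ell\le d\le r_*\ell/(2K_1)$ is not
exceptional. For this $d$, \eqref{eq:good-time} shows that
$\omega(t_d,r)<\varepsilon_0$ for all dyadic $r\le2d$. Apply
Lemma~\ref{lem:small} with $t_0=t_d$ and $r_0=2d$. Since
$d^2\le T-t_d\le2d^2$, it gives $R(T)\le1/d\le C/\ell$.
\end{proof}

\subsection{A bound up to the initial time}

\begin{proposition}\label{prop:uniform}
A global admissible solution satisfies
\begin{equation}\label{eq:uniform}
 R(t)\le C(1+t^{-3/2})\quad(t>0),\qquad \sup_{t\ge0}R(t)\le R_\infty,
\end{equation}
where $R_\infty$ depends only on $\budget$ and $\|f_0\|_{0,\infty}$.
\end{proposition}
\begin{proof}
The first bound is \eqref{eq:upper} for $t\le1$. For $t>1$, apply
\eqref{eq:upper} on $[t-1,t]$ and use the conservation laws. For $t\le1$, let
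$R^*(t)=\sup_{0<s\le t}R(s)$. Lemma~\ref{lem:volterra} with $t_0=0$ gives
\[
 R^*(t)\le\|f_0\|_{0,\infty}+Ct^{1/5}(1+R^*(t))^2 .
\]
The function $R^*$ is bounded and continuous, so
$R^*(0+)\le\|f_0\|_{0,\infty}$. By continuity, $R^*\le\|f_0\|_{0,\infty}+1$ on
an interval whose length depends only on $\budget$ and $\|f_0\|_{0,\infty}$.
The first bound covers the remaining times.
\end{proof}

\section{Velocity moments and global regularity}\label{sec:continuation}

In this section $0\le f_0\in\mathcal S$, and constants may depend on $f_0$.
They remain independent of the kernel $B$.

\subsection{Production of moments}
For $k>2$, set
\[
 M_k(t)=\iint|v|^kf\dd v\dd x,\qquad
 P_k(t)=\int_\Omega\iint\min\{|v|,|v_*|\}^{k+1}ff_*\dd v\dd v_*\dd x .
\]
The first two inequalities below are forms of Povzner's inequality
\cite{Povzner,Bobylev}. The third uses the diffusion.

\begin{lemma}\label{lem:moments}
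A global admissible solution satisfies $M_k'\le C_kP_k$. If $B=a$, then
\begin{equation}\label{eq:povzner}
 M_k'+c_k\iint\rho|v|^{k+1}f\dd v\dd x\le C_kP_k .
\end{equation}
For every kernel \eqref{eq:B} and every $t\ge0$,
\begin{equation}\label{eq:production}
 \int_0^te^sP_k(s)\dd s\le C_k\int_0^te^s(1+M_k(s))\dd s .
\end{equation}
In particular, $M_k(t)\le C_ke^{C_kt}$.
\end{lemma}
\begin{proof}
Put $\mathcal E=|v|^2+|v_*|^2$. Since
$|v'|^2=\mathcal E/2+a\,\bar v\cdot\sigma$, the variable $|v'|^2$ is uniformly
distributed on a subinterval of $[0,\mathcal E]$ centered at $\mathcal E/2$.
The same holds for $|v_*'|^2$. By convexity,
\[
 \Psi:=\int_{\Sph}\bigl(|v'|^k+|v_*'|^k\bigr)\dd\sigma-|v|^k-|v_*|^k
 \le\frac4{k+2}\mathcal E^{k/2}-|v|^k-|v_*|^k .
\]
Suppose that $|v_*|\le|v|$. As $k>2$, there is $\eta_k\in(0,1/2]$ such that
$|v_*|\le\eta_k|v|$ implies $\Psi\le-c_k|v|^k$ and $a\ge|v|/2$. In the
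remaining case, $a|\Psi|+|v|^{k+1}\le C_k|v_*|^{k+1}$. The first two assertions
follow from $M_k'=\frac12\int_\Omega\iint B\Psi ff_*$.

For $\lambda>0$ define
\[
 \rho_\lambda=\int_{\{|v|>\lambda\}}f\dd v,\qquad
 n_\lambda(t)=\lambda^{-1}\int_\Omega\int_{\{|v|>\lambda/2\}}|v|f(t)\dd v\dd x,
\]
and let $n_\lambda(t)=0$ for $t<0$. Then $n_\lambda\le2E\lambda^{-2}$, and
\begin{equation}\label{eq:layers}
 P_k=(k+1)\int_0^\infty\lambda^k\|\rho_\lambda\|_2^2\dd\lambda,\qquad
 \int_0^\infty\lambda^{k-1}n_\lambda\dd\lambda=\frac{2^{k-1}}{k-1}M_k .
\end{equation}
For $\lambda\le1$ we use $\|\rho_\lambda\|_2^2\le R_\infty M$. For
$\lambda>1$, put $\tau_\lambda=\lambda^{-2/3}$ and apply \eqref{eq:duhamel}
with $t_0=\max\{0,t-\tau_\lambda\}$. If $t\ge\tau_\lambda$, the first term
contributes at most $C\lambda^{1/2}n_\lambda(t-\tau_\lambda)$ to
$\|\rho_\lambda(t)\|_2$, by \eqref{eq:heat}. Otherwise it contributes at most
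$\lambda^{-k}\|f_0\|_{k,2}$.

In the gain term we may take $|v_*|\le|v|$. Then $|v'|>\lambda$ requires
$|v|>\lambda/2$. The function $\kappa(\tau,\cdot)$ in \eqref{eq:K-two} is
increasing and concave, and it vanishes at zero. Thus
$\kappa(\tau,a)\le(2|v|/\lambda)\kappa(\tau,\lambda)$ for these velocities.
Apply Minkowski's inequality and \eqref{eq:K-two}, and bound the integral in
$v_*$ by $R_\infty$. We obtain
\[
 \|\rho_\lambda(t)\|_2\le C_k\lambda^{-k}+C\lambda^{1/2}\tilde n_\lambda(t),
\]
where
\[
 \tilde n_\lambda(t)=n_\lambda(t-\tau_\lambda)
 +\lambda^{-1/2}\int_0^{\tau_\lambda}\kappa(\tau,\lambda)n_\lambda(t-\tau)\dd\tau .
\]
Splitting at $\tau=\lambda^{-2}$ gives
$\int_0^{\tau_\lambda}\kappa(\tau,\lambda)\dd\tau\le10\lambda^{1/2}$. Hence
$\tilde n_\lambda\le C\lambda^{-2}$, and
\[
 \|\rho_\lambda(t)\|_2^2\le C_k\lambda^{-2k}+C\lambda^{-1}\tilde n_\lambda(t),\qquad
 \int_0^te^s\tilde n_\lambda(s)\dd s\le C\int_0^te^sn_\lambda(s)\dd s .
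\]
The second inequality uses $\tau_\lambda\le1$. Together with \eqref{eq:layers},
these bounds prove \eqref{eq:production}. Gronwall's inequality for $e^tM_k(t)$
gives the last assertion.
\end{proof}

Moments in $L^1$ give bounds in $Y_{k,\infty}$ after three applications of the
heat kernel.

\begin{lemma}\label{lem:smoothing}
Let $f$ be a mild solution on $[0,T]$ with a kernel \eqref{eq:B} and datum
$f_0\in\mathcal S$. Suppose that
$\|f(t)\|_{k,1}+\|Q_B(f,f)(t)\|_{k,1}\le A_k$ for all $k$ and all $t\le T$. Then
\begin{equation}\label{eq:smoothing}
 \sup_{0\le t\le T}\|f(t)\|_{k,\infty}
 +\sup_{1\le t\le T}\|\nabla_xf(t)\|_{k,\infty}\le C_k,
\end{equation}
where the second term is omitted if $T<1$. The constants depend on $f_0$ and
the numbers $A_j$, but not otherwise on $T$.
\end{lemma}
\begin{proof}
Use \eqref{eq:duhamel} with $t_0=\max\{0,t-1\}$, and take suprema over $[0,T]$.
If $0\le1/q-1/p<2/3$, then \eqref{eq:heat} gives
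\[
 \sup\|f\|_{k,p}\le\|f_0\|_{k,p}+CA_k+C_{p,q}\sup\|Q_B(f,f)\|_{k,q}.
\]
Apply this for all $k$ with $(q,p)=(1,5/2)$, then $(5/4,5)$, and then
$(5/2,\infty)$. In the second and third steps, \eqref{eq:bilinear} bounds the
collision term by the result of the preceding step. Finally,
\eqref{eq:bilinear} bounds $Q_B(f,f)$ in $Y_{k,\infty}$, and
$\|\nabla G_\tau\|_1\le C\tau^{-1/2}$ gives the gradient estimate.
\end{proof}

To verify the hypothesis of this lemma we shall use
\begin{equation}\label{eq:Q-one}
 \|Q_B(f,f)\|_{k,1}\le C_k\|\rho\|_\infty\|f\|_{k+1,1},
\end{equation}
which follows from \eqref{eq:weak}.

\subsection{Existence, uniqueness and smoothness}
Write $\mathcal Q(g,h)=Q(g,h)+Q(h,g)$. The following weighted estimate loses no
moment of $h$. The cancellation is classical for the homogeneous equation
\cite{DiBlasio,MW}.

\begin{lemma}\label{lem:linear}
Let $g\ge0$ be bounded in every $Y_{j,\infty}$, and let $h$ and $F$ be bounded
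in every $Y_{j,1}$, on $[0,T]$. Suppose that
$h_t+v\cdot\nabla_xh-\Delta_xh=\mathcal Q(g,h)+F$ in the mild sense. Then, for
$k\ge2$,
\begin{equation}\label{eq:linear}
 \|h(t)\|_{k,1}\le\Bigl(\|h(0)\|_{k,1}+\int_0^t\|F\|_{k,1}\dd s\Bigr)
 \exp\Bigl(C_k\int_0^t\|g\|_{k+1,\infty}\dd s\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
Test the equation with $\jv v^k\sgn h$, using smooth approximations of the
sign. Transport contributes zero, and diffusion has the favorable sign. At
fixed $(t,x)$,
\[
 \int\mathcal Q(g,h)\jv v^k\sgn h\dd v
 \le\iint a\,g_*|h|\int_{\Sph}
 \bigl(\jv{v'}^k+\jv{v_*'}^k+\jv{v_*}^k-\jv v^k\bigr)\dd\sigma\dd v\dd v_* .
\]
Conservation of energy in a collision gives
\[
 \jv{v'}^k+\jv{v_*'}^k\le\bigl(\jv v^2+\jv{v_*}^2\bigr)^{k/2}
 \le\jv v^k+C_k\jv v^{k-2}\jv{v_*}^k .
\]
Since $a\le\jv v\jv{v_*}$, the collision term integrated in $x$ is at most
$C_k\|g\|_{k+1,\infty}\|h\|_{k,1}$. Apply Gronwall's inequality.
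\end{proof}

\begin{proposition}\label{prop:global}
On either domain, every $0\le f_0\in\mathcal S$ gives a unique global strong
solution of \eqref{eq:boltzmann}. It belongs to
$C^\infty([0,\infty);\mathcal S)$ and satisfies \eqref{eq:uniform}.
\end{proposition}
\begin{proof}
Proposition~\ref{prop:truncated} provides global admissible solutions $f_n$
with datum $f_0$ and kernels
\[
 B_n=\frac n{n+\rho_n}\min\{a,n\},\qquad \rho_n=\int f_n\dd v .
\]
Fix $T>0$. By Proposition~\ref{prop:uniform}, $\rho_n\le R_\infty$.
Lemma~\ref{lem:moments}, \eqref{eq:Q-one} and Lemma~\ref{lem:smoothing} bound
$f_n$ in every $Y_{k,1}\cap Y_{k,\infty}$ on $[0,T]$, uniformly in $n$. Since
$0\le a-B_n\le(a^2+aR_\infty)/n$,
\[
 \|Q_{B_n}(f_n,f_n)-Q(f_n,f_n)\|_{k,1}\le C_{k,T}/n .
\]
We have the identity
\begin{equation}\label{eq:polar}
 Q(f,f)-Q(\tilde f,\tilde f)=\mathcal Q\bigl(\tfrac12(f+\tilde f),f-\tilde f\bigr).
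\end{equation}
Lemma~\ref{lem:linear} therefore shows that $(f_n)$ is a Cauchy sequence in
every $C([0,T];Y_{k,1})$. The limit $f$ inherits the $Y_{k,\infty}$ bounds by
Fatou's lemma, and it is a mild solution by \eqref{eq:bilinear}. Uniqueness
also follows from \eqref{eq:polar} and Lemma~\ref{lem:linear}. The solution is
admissible with $B=a$, so \eqref{eq:uniform} holds.

For smoothness we take difference quotients along the symmetries of the
equation. For $\xi=(y,w)\in\R^6$ with $0<|\xi|\le1$, put
\[
 \mathsf T_\xi f(t,x,v)=f(t,x+y+tw,v+w),\qquad
 \mathsf D_\xi=\frac{\mathsf T_\xi-1}{|\xi|},\qquad
 \mathsf A_\xi=\frac{\mathsf T_\xi+1}2 .
\]
These operators commute with one another and with
$\partial_t+v\cdot\nabla_x-\Delta_x$. Moreover,
\[
 \mathsf D_\xi Q(g,h)=Q(\mathsf D_\xi g,\mathsf A_\xi h)+Q(\mathsf A_\xi g,\mathsf D_\xi h).
\]
We claim that $h=\mathsf D_{\xi_1}\cdots\mathsf D_{\xi_n}f$ is bounded in every
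$Y_{k,1}\cap Y_{k,2}$ on $[0,T]$, uniformly in $\xi_1,\dots,\xi_n$. This holds
for $n=0$. For $n\ge1$, the function $h$ solves the equation in
Lemma~\ref{lem:linear} with
$g=\mathsf A_{\xi_1}\cdots\mathsf A_{\xi_n}f\ge0$. The source $F$ is a finite
sum of terms $Q(h_1,h_2)$, where $h_1$ and $h_2$ are averages of translates of
difference quotients of order less than $n$. The induction hypothesis and
\eqref{eq:bilinear} with $p_1=p_2=2$ bound $F$ in every $Y_{k,1}$. Since
$f_0\in\mathcal S$, \eqref{eq:linear} bounds $h$ in these spaces. The whole
right side of the equation for $h$ is then bounded in every $Y_{k,1}$.
Duhamel's formula and $\|G_\tau\|_2\le C(1+\tau^{-3/4})$ bound $h$ in
$Y_{k,2}$, which proves the claim.

Let the increments tend to zero. All distributional derivatives of $f(t)$ along
$\nabla_x$ and $\nabla_v+t\nabla_x$ are measures with finite velocity moments
of all orders, uniformly on $[0,T]$. As the order is arbitrary, $f(t)$ is
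smooth and bounded in $\mathcal S$. Interpolation gives continuity in time with
values in $\mathcal S$. Since $Q$ is a continuous bilinear map on $\mathcal S$,
the equation gives all time derivatives.
\end{proof}

\section{Relaxation to the Maxwellian on the torus}\label{sec:relaxation}

Let $\Omega=\T$ and $M>0$, and let $f$ be the solution of
Proposition~\ref{prop:global}. A lower bound for the density makes
\eqref{eq:povzner} coercive and gives estimates that are uniform in time.

\subsection{A lower bound and uniform moments}

\begin{lemma}\label{lem:lower}
There is $c>0$, depending only on $M$ and $E$, such that $\rho(t,x)\ge c$ for
$t\ge2$. For every $k$,
\begin{equation}\label{eq:uniform-norms}
 \sup_{t\ge0}\|f(t)\|_{k,\infty}+\sup_{t\ge1}\|\nabla_xf(t)\|_{k,\infty}<\infty .
\end{equation}
\end{lemma}
\begin{proof}
Let $t\ge2$. On $[t-1,t]$, \eqref{eq:uniform} and $m^2\le\rho\en$ bound
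$\|\rho\|_\infty+\|m\|_2$ in terms of $M$ and $E$. Thus
$\|L(s,\cdot,v)\|_2\le C\jv v$ there. At fixed $v$, the Feynman--Kac formula
expresses the kernel of $U(t,t-1)$ as
\[
 G_1(x-y-v)\,\mathbb E\exp\Bigl(-\int_0^1L(t-1+\tau,X_\tau,v)\dd\tau\Bigr).
\]
Here $X$ is the bridge from $y$ to $x$, and $X_\tau$ has the density
\[
 z\mapsto\frac{G_\tau(z-y-\tau v)\,G_{1-\tau}(x-z-(1-\tau)v)}{G_1(x-y-v)}.
\]
For $1/2\le s\le1$, the periodic kernel $G_s$ lies between two positive
constants. The $L^2$ norm of this density is therefore at most
$C\min\{\tau,1-\tau\}^{-3/4}$, which is integrable in $\tau$. By Jensen's
inequality, the kernel of $U(t,t-1)$ is at least $ce^{-C\jv v}$. At least half
of the mass has $|v|^2\le2E/M$. The inequality $f(t)\ge U(t,t-1)f(t-1)$ now
gives the lower bound for $\rho$.

For $t\ge2$ and $k>2$, \eqref{eq:povzner} becomes $M_k'+c_kM_{k+1}\le C_kP_k$.
Multiply by $e^t$ and use \eqref{eq:production}, together with the bound for
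$M_k$ on $[0,2]$. This gives
\[
 e^tM_k(t)\le C_k+\int_2^te^s\bigl(C_k(1+M_k)-c_kM_{k+1}\bigr)\dd s .
\]
For every $A>0$ we have $M_{k+1}\ge AM_k-A^{k+1}M$. With $A$ large, the
integrand is at most $C_ke^s$. Hence all moments are bounded on $[0,\infty)$.
Lemma~\ref{lem:smoothing} and \eqref{eq:Q-one} give \eqref{eq:uniform-norms}.
\end{proof}

\subsection{Approach to the Maxwellian}
We use two published results for hard spheres.

\begin{enumerate}
\item[(LM)] (Lu and Mouhot \cite{LM}.) There are $C,\lambda_1>0$, depending
only on $\Mx$, with the following property. Every nonnegative conservative
solution of the homogeneous equation $F_t=Q(F,F)$ with the mass, momentum and
energy of $\Mx$ satisfies $\|F(t)-\Mx\|_{L^1(\R^3)}\le Ce^{-\lambda_1t}$.

\item[(GMM)] (Gualdani, Mischler and Mouhot \cite[Section~4]{GMM}.) The
operator $\mathcal Lh=\mathcal Q(\Mx,h)-v\cdot\nabla_xh$ generates a strongly
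continuous semigroup on $Y_{3,1}=L^1(\T\times\R^3;\jv v^3)$. There are
$C,\lambda_2>0$ such that
$\|e^{t\mathcal L}h\|_{3,1}\le Ce^{-\lambda_2t}\|h\|_{3,1}$ whenever $h$ has
zero total mass, momentum and energy.
\end{enumerate}

The second result is written in \cite{GMM} for a normalized Maxwellian. A
Galilean transformation and a dilation of velocity reduce $\Mx$ to that case,
up to a positive factor in front of the collision operator. This factor affects
only the values of $C$ and $\lambda_2$.

\begin{lemma}\label{lem:approach}
We have $\liminf_{t\to\infty}\|f(t)-\Mx\|_{3,1}=0$.
\end{lemma}
\begin{proof}
Let $\mathcal I(t)=\iint|\nabla_xf|^2/f\dd v\dd x$, where the integrand is zero
on $\{f=0\}$. For $0<\delta<1/2$, put $f_\delta=f+\delta e^{-|v|^2}$. Then
\[
 \frac d{dt}\iint f_\delta\log f_\delta\dd v\dd x
 +\iint\frac{|\nabla_xf|^2}{f_\delta}\dd v\dd x
 =\iint Q(f,f)\log f_\delta\dd v\dd x .
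\]
Boltzmann's $H$ theorem gives
$\int Q(f_\delta,f_\delta)\log f_\delta\dd v\le0$. On a finite time interval we
have $|\log f_\delta|\le C+|\log\delta|+|v|^2$, and
$Q(f,f)-Q(f_\delta,f_\delta)$ is $O(\delta)$ in $Y_{2,1}$. The right side is
thus at most $C\delta|\log\delta|$. Integrate in time and let
$\delta\downarrow0$. Since $f\log f\ge-|v|^2f-e^{-|v|^2}$, we obtain
$\int_0^\infty\mathcal I\dd t<\infty$.

Choose $s_n\to\infty$ with $\mathcal I(s_n)\to0$, and set
$\bar f_n=\int_{\T}f(s_n)\dd x$. Poincar\'e's inequality in $L^1$ gives
\[
 \|f(s_n)-\bar f_n\|_{0,1}\le C\|\nabla_xf(s_n)\|_{0,1}
 \le C(M\mathcal I(s_n))^{1/2}\to0 .
\]
By interpolation with \eqref{eq:uniform-norms}, the convergence holds in every
$Y_{k,1}$.

Let $F_n$ be the strong solution with datum $\bar f_n$. By uniqueness it is
independent of $x$, so it solves the homogeneous equation. For such solutions
$P_k\le\budget M_k$. Lemma~\ref{lem:moments} and \eqref{eq:uniform-norms}
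therefore bound $\|F_n\|_{3,\infty}$ on each finite interval, uniformly in $n$.
For fixed $\tau>0$, Lemma~\ref{lem:linear} gives
$\|f(s_n+\tau)-F_n(\tau)\|_{2,1}\to0$. By (LM),
\[
 \limsup_{n\to\infty}\|f(s_n+\tau)-\Mx\|_{0,1}\le Ce^{-\lambda_1\tau}.
\]
Let $\tau\to\infty$ and interpolate once more with \eqref{eq:uniform-norms}.
\end{proof}

\subsection{Completion of the periodic case}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
Proposition~\ref{prop:global} and Lemma~\ref{lem:lower} give existence,
uniqueness, smoothness and \eqref{eq:main-density}. Put $h=f-\Mx$ and
$y(t)=\|h(t)\|_{3,1}$. On $\T$ we have
$\|g\|_\infty\le C\|g\|_1^{1/4}\|g\|_{W^{1,\infty}}^{3/4}$. H\"older's
inequality in $v$ and \eqref{eq:uniform-norms} thus give, for $t\ge1$,
\begin{equation}\label{eq:interpolation}
 \|h(t)\|_{k,\infty}\le C_ky(t)^{1/4}.
\end{equation}
By \eqref{eq:bilinear},
\[
 \|Q(h,h)\|_{3,1}\le C\|h\|_{4,2}^2\le C\|h\|_{3,1}\|h\|_{5,\infty}\le Cy^{5/4}.
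\]

The equation for $h$ is $h_t=(\mathcal L+\Delta_x)h+Q(h,h)$. Both $h$ and
$Q(h,h)$ have zero total mass, momentum and energy. The operator
$e^{t\Delta_x}$ is an average of spatial translations, so it commutes with
$e^{t\mathcal L}$ and is a contraction on $Y_{3,1}$. By (GMM), for
$t\ge t_*\ge1$,
\[
 y(t)\le Ce^{-\lambda_2(t-t_*)}y(t_*)+C\int_{t_*}^te^{-\lambda_2(t-s)}y(s)^{5/4}\dd s .
\]
Hence $Z(t)=\sup_{t_*\le s\le t}e^{\lambda_2(s-t_*)/2}y(s)$ satisfies
$Z\le Cy(t_*)+CZ^{5/4}$, with $C$ independent of $t_*$. By
Lemma~\ref{lem:approach}, we can choose $t_*$ with $y(t_*)$ as small as we
wish. A continuity argument then bounds $Z$ on $[t_*,\infty)$. Together with
\eqref{eq:interpolation} and \eqref{eq:uniform-norms}, this proves
\eqref{eq:main-decay} with $\mu=\lambda_2/8$ when $\nu=1$. The substitution at
the start of Section~\ref{sec:structure} gives the general case.
\end{proof}

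\section{Decay of the density in the whole space}\label{sec:whole}

The constant in Proposition~\ref{prop:upper} depends only on a bound for the
mass and the energy. Rescaling a long time interval to unit length preserves
the energy and decreases the mass, so the same constant governs large times.

\begin{proof}[Proof of Theorem~\ref{thm:cauchy}]
Proposition~\ref{prop:global} gives the solution and the bound
$R(t)\le Ct^{-3/2}$ for $t\le1$. Let $t\ge1$, and consider $f_\lambda$ from
\eqref{eq:scaling} with $\gamma=1$ and $\lambda=\sqrt t$. It is a global strong
solution with mass $M/t$ and energy $E$. The supremum of its density at time
$s$ is $R_\lambda(s)=\sqrt t\,R(ts)$. By Proposition~\ref{prop:upper},
$R_\lambda\le C$ on $[1/2,1]$, where $C$ depends only on $M$ and $E$.

Apply Lemma~\ref{lem:volterra} to $f_\lambda$ on $[1-\eta,1]$, with
$0<\eta\le1/2$. This gives
\[
 R_\lambda(1)\le C\eta^{-3/2}M/t+C\eta^{1/5}\sup_{[1/2,1]}R_\lambda .
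\]
Fix $\eta$ so that the last coefficient is at most $1/8$. In the original
variables,
\[
 R(t)\le Ct^{-3/2}+\tfrac18\sup_{[t/2,t]}R,\qquad t\ge1 .
\]
For each $T\ge1$, the finite quantity $Z=\sup_{0<t\le T}t^{3/2}R(t)$ therefore
satisfies $Z\le C+2^{-3/2}Z$. This proves the first bound in
\eqref{eq:main-cauchy}.

Finally, \eqref{eq:weak} gives
$\|Q(f,f)(t)\|_{0,1}\le4R(t)\|m(t)\|_1\le Ct^{-3/2}$. Since
$\frac d{dt}\int f\dd x=\int Q(f,f)\dd x$, the velocity distribution converges
in $L^1(\R^3)$ at the rate stated in \eqref{eq:main-cauchy}.
\end{proof}

\appendix
\section{The truncated equation}\label{app:truncated}

Following \cite{DL89}, we truncate the relative speed and divide the collision
operator by a function of the density. The resulting nonlinearity is globally
Lipschitz in $L^1$, and its kernel still has the form \eqref{eq:B}.

\begin{proposition}\label{prop:truncated}
Let $0\le f_0\in\mathcal S$ and $n\ge1$. There is a global admissible solution
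with datum $f_0$ and kernel $B_n=n(n+\rho)^{-1}\min\{a,n\}$, where $\rho$ is
the density of the solution.
\end{proposition}
\begin{proof}
Let $Q_n$ be the collision operator with kernel $\min\{a,n\}$. For $f\ge0$ with
density $\rho_f$, set $\mathcal N(f)=n(n+\rho_f)^{-1}Q_n(f,f)$. At fixed $x$
we have $\|Q_n(g,h)\|_{L^1_v}\le2n\|g\|_{L^1_v}\|h\|_{L^1_v}$. If $f,g\ge0$
and $\rho_g\le\rho_f$ at that point, then
\begin{align*}
 \|\mathcal N(f)-\mathcal N(g)\|_{L^1_v}
 &\le\frac{4n^2\rho_f}{n+\rho_f}\|f-g\|_{L^1_v}
 +\frac{2n^2\rho_g^2\,|\rho_f-\rho_g|}{(n+\rho_f)(n+\rho_g)}\\
 &\le6n^2\|f-g\|_{L^1_v}.
\end{align*}
By symmetry, $\mathcal N$ is globally Lipschitz on the nonnegative cone of
$Y_{0,1}$. We also have $\|\mathcal N(f)\|_{k,1}\le C_kn^2\|f\|_{k,1}$. The
collision frequency is at most $n^2$, so $\mathcal N(f)+n^2f\ge0$.

The semigroup $S$ preserves positivity and is a strongly continuous contraction
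semigroup on each $Y_{k,1}$. Picard iteration for
\[
 f(t)=e^{-n^2t}S(t)f_0+\int_0^te^{-n^2(t-s)}S(t-s)\bigl(\mathcal N(f)+n^2f\bigr)(s)\dd s
\]
therefore converges in the nonnegative cone of $C([0,T];Y_{0,1})$, for every
$T$. The limit is a mild solution with kernel $B_n$. The iterates are bounded
in each $Y_{k,1}$ on $[0,T]$. By Fatou's lemma and interpolation,
$f\in C([0,T];Y_{k,1})$ for all $k$. Lemma~\ref{lem:smoothing}, whose proof
uses only \eqref{eq:heat} and \eqref{eq:bilinear}, then gives the
$Y_{k,\infty}$ bounds required by Definition~\ref{def:strong}.
\end{proof}

\end{document}
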